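\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bA{\mathbb{A}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\bb{\mathbf{b}}
\def\one{\mathbf{1}}
\def\e{\varepsilon}
\newcommand{\sn}[1]{[\![#1]\!]}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The nonlinear stochastic wave equation: Global pathwise solutions for white and time-correlated noises, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a pathwise solution theory for the one-dimensional wave equation with nonlinear multiplicative noise. The noise may be space-time white, or any stationary Gaussian noise whose covariance is a nonnegative Radon measure. Outside a single null set, the equation has a unique global solution for every bounded smooth diffusion coefficient and all locally Lipschitz initial data. The method also solves, locally, the two-parameter equation driven by a fractional Brownian sheet with Hurst index $H\in(5/11,1/2]$, which lies beyond Young integration. Only linear and quadratic functionals of the noise are needed.

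We give two applications. One is a Wong--Zakai theorem with an explicit correction. The other is a quantitative central limit theorem for spatial averages of the \emph{nonlinear} equation with noise \emph{correlated in time}.
\end{abstract}

\section{Introduction}

The theory of rough paths \cite{Lyons} splits the solution of a stochastic equation into two tasks. One first estimates a few explicit functionals of the noise, and one then solves the equation for each realization by a deterministic argument. No martingale is involved, so the noise may be correlated in time, and the exceptional null set does not depend on the data. For parabolic equations this program was carried out in \cite{GIP15,Hairer,HP}. Hyperbolic equations are less tractable, because singularities travel along characteristics and are not smoothed out.

This paper concerns the equation
\begin{equation}\label{wave}
\begin{cases}
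\partial_t^2u=\partial_x^2u+\sigma(u)\dot W+b(u)\\
u(0,\cdot)=u_0,\quad \partial_tu(0,\cdot)=v_0
\end{cases}
\quad\text{on }\bR_+\times\bR,
\end{equation}
under the following standing assumptions.
\begin{itemize}
\item[(i)] $W$ is a centered Gaussian noise on $\bR^2$ with
\[
\bE[W(f)W(g)]=\int_{\bR^2}\int_{\bR^2}f(p)g(p+q)\,dp\,\Lambda(dq),
\]
where $\Lambda$ is a symmetric, nonnegative and nonnegative definite Radon measure.
\item[(ii)] $\sigma\in C_b^4$, that is, $\sigma$ and its first four derivatives are bounded and continuous. The drift $b$ is bounded and Lipschitz, $u_0$ is locally Lipschitz, and $v_0$ is Borel and locally bounded.
\end{itemize}
Assumption (i) covers space-time white noise, the noises of \cite{Dalang} that are white in time, and the noises with
\begin{equation}\label{product}
\Lambda(dt,dx)=\gamma_0(t)\,dt\,\gamma(dx)
\end{equation}
studied by Balan, Nualart, Quer-Sardanyons and Zheng \cite{BNQZ}. These authors treat $\sigma(u)=u$ through Wiener chaos expansions. They observe that a solution theory for nonlinear $\sigma$ is missing once the noise is correlated in time.

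Let us pass to null coordinates. For $T\in\{1,2,4,\dots\}$ put
\[
z=(r,s)=(t+x+T/2,\;t-x+T/2),\qquad \bS=[0,T]^2,
\]
and let $\Delta$ be the triangle $\bS\cap\{t\ge0\}$. For $B\subset\bS$ let $X(B)=\frac12W(\one_{B\cap\Delta})$, and put $X(r,s)=X([0,r]\times[0,s])$. The free wave has the form $\varphi(r)+\psi(s)$ with $\varphi,\psi$ Lipschitz, and the mild form of \eqref{wave} reads
\begin{equation}\label{sheet}
u(r,s)=\varphi(r)+\psi(s)+\int_{[0,r]\times[0,s]}\sigma(u)\,dX+\int_{[0,r]\times[0,s]}\bb(z,u(z))\,dz,
\end{equation}
with $\bb(z,y)=\frac14\one_\Delta(z)b(y)$.

For noise that is white in time, \eqref{sheet} is solved by martingale methods \cite{Cairoli,CN,Dalang,Walsh}. Quer-Sardanyons and Tindel \cite{QT} gave a pathwise theory for sheets whose H\"older exponents exceed $1/2$, using Young integrals; see also \cite{Harang}. This excludes white noise and the rougher members of the class \eqref{product}. Below the exponent $1/2$, Chouk and Gubinelli \cite{CG} constructed integrals of functions of the sheet itself, but solving \eqref{sheet} was left open. The linear equation has been treated in the Stratonovich sense in \cite{Chen,CDST}. Recently, Chapouto, Li and Oh \cite{CLO} developed a pathwise approach to stochastic wave equations that combines Fourier restriction norms with controlled paths. To our knowledge, no pathwise theory was available for \eqref{wave} with space-time white noise.

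The obstruction is that an increment of $u$ in the variable $r$ involves the noise along a whole strip. To integrate it one needs the fine structure of $u$ in the variable $s$, which in turn involves strips in the other direction. An expansion in iterated integrals therefore does not terminate.

We replace such an expansion by an algebra of \emph{admissible} functions, defined in Section \ref{sec21}. Roughly speaking, $u$ is admissible if it is H\"older continuous and its one-parameter Riemann sums against strips of the noise converge at a polynomial rate, up to a term controlled by the covariance.

\begin{definition}{\rm
A continuous function $u$ on $\bR_+\times\bR$, extended to $t<0$ by the free wave, is a \emph{pathwise solution} of \eqref{wave} if, for every $T$, it is admissible on $\bS$ and satisfies \eqref{sheet}. The integral against $X$ is the limit of dyadic Riemann sums in which the integrand is evaluated at lower left corners.}
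\end{definition}

We can now state the main result.

\begin{theorem}\label{MR1}
Assume {\rm(i)}. There is an event of probability one on which, for every $(\sigma,b,u_0,v_0)$ as in {\rm(ii)}, equation \eqref{wave} has exactly one pathwise solution on $\bR_+\times\bR$. On this event, the solutions converge locally uniformly along any sequence of initial data that converges locally uniformly and satisfies {\rm(ii)} with common local bounds. For fixed data and $\alpha<1/2$, the $\alpha$-H\"older norm of $u$ on each compact set has moments of all orders.
\end{theorem}

The deterministic part of the proof does not stop at the regularity of white noise.

\begin{theorem}\label{MR2}
Let $X$ be a fractional Brownian sheet on $[0,1]^2$ with both Hurst indices equal to $H\in(5/11,1/2]$, and define integrals by trapezoidal dyadic Riemann sums. Almost surely, for every $\sigma\in C_b^4$ and all Lipschitz $\varphi,\psi$, equation \eqref{sheet} with $\bb=0$ has a unique admissible solution on some square $[0,T']^2$ with $T'>0$.
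\end{theorem}

\begin{remark}{\rm
(i) Since the null set is fixed in advance, the data in Theorem \ref{MR1} may be random and anticipating.

(ii) For noise correlated in time, our integral is not the Skorokhod integral used in \cite{BNQZ}. It is the one selected by smooth approximation; see Theorem \ref{MR3}.

(iii) The proof uses the boundedness of $\sigma$ and is specific to one space dimension. For $H<1/2$ we prove only local existence, and we do not expect $5/11$ to be optimal.}
\end{remark}

Let us explain the two main steps. The first is to show that integration preserves admissibility. On a strip of width $h$, we replace the integral by a Riemann sum with the much finer mesh $h^2$ along the strip. The error is controlled by admissibility in the \emph{other} direction, and it is small enough for Young integration. The Riemann sum is explicit in the noise, and estimating it crudely costs a smaller power of $h$ than is gained from cancellations in the quadratic functionals of $X$. Each direction thus closes the estimate for the other one.

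The second step is global existence. A cell of side $\delta$ carries a noise of size $\delta\sqrt{\log(1/\delta)}$, and a characteristic crosses $1/\delta$ cells. The problem is therefore critical, up to a logarithm. We beat the logarithm by refining the grid as time advances.

Pathwise integration along dyadic partitions goes back to F\"ollmer \cite{Follmer}; see also \cite{GIP16}. Splitting a function into an explicit rough part and a smoother remainder is the principle of paracontrolled calculus \cite{GIP15}. It was adapted to waves in \cite{GKO} and, in null coordinates, to wave maps with Brownian data in \cite{BLS}.

\medskip
\noindent\textbf{Notation A.} (1) We write $a\lesssim a'$ if $a\le Ca'$ with $C$ depending only on the exponent $\alpha$ fixed below and on the number of components of the functions involved. Constants called $C$ may depend on further fixed parameters.

\noindent(2) The letters $h,k,\ell,\delta,\tau$ denote numbers in $\{1,\frac12,\frac14,\dots\}$. A \emph{dyadic interval} has the form $I=[jh,(j+1)h)$, so its length $|I|$ is at most one. Its left and right halves are $I^-$ and $I^+$, its left endpoint is $r_I$ or $s_I$, and $\cD_k(I)$ is the set of its dyadic subintervals of length $k$. A \emph{cell} is a product of two dyadic intervals of equal length.

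\noindent(3) The \emph{transpose} of a statement is obtained by exchanging $r$ and $s$. We write $z<z'$ if $r<r'$ and $s<s'$.

\subsection{Approximation by smooth noises}

Let $\eta\in C_c^\infty(\bR^2)$ be a probability density, and put $\check\eta(p)=\eta(-p)$ and $\eta_\e=\e^{-2}\eta(\cdot/\e)$. Let $u_\e$ be the classical mild solution of \eqref{wave} with $\dot W$ replaced by $\dot W_\e=\eta_\e*\dot W$. Drift corrections for two-parameter equations were found by martingale methods in \cite{CF,FN,Hajek}. The next theorem needs no mixing or adaptedness, and is the hyperbolic counterpart of the theorem of Hairer and Pardoux \cite{HP}.

\begin{theorem}\label{MR3}
Assume {\rm(i)} and {\rm(ii)}, and suppose that $\Lambda$ does not charge $\{|x|=|t|\}\setminus\{0\}$.

{\rm(1)} As $\e\to0$, $u_\e$ converges in probability, locally uniformly, to the pathwise solution of \eqref{wave} with drift $b+c_\eta\sigma\sigma'$, where
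\[
c_\eta=\frac{\Lambda(\{0\})}{2}\int_{\{|x|<t\}}(\eta*\check\eta)(t,x)\,dt\,dx.
\]
In particular, there is no correction for the noises \eqref{product}.

{\rm(2)} If $W$ is white in time, the pathwise solution is a version of the Walsh--Dalang solution.
\end{theorem}

\subsection{Gaussian fluctuation of spatial averages}

Quantitative central limit theorems for the noises \eqref{product} were proved in \cite{BNQZ} for $\sigma(u)=u$, by combining a second-order Poincar\'e inequality \cite{NPR,Vidotto} with the chaos expansion. We obtain the required derivative estimates from the pathwise theory. As in the work of Cass, Litterer and Lyons \cite{CLL} on rough differential equations, their integrability comes from Borell's inequality.

Fix $t>0$ and put
\[
F_R=\int_{-R}^R\big(u(t,x)-\bE[u(t,x)]\big)dx,\qquad V_R={\rm Var}(F_R),\qquad \gamma_R=\gamma([-3R,3R]).
\]

\begin{theorem}\label{MR4}
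Assume {\rm(i)} and \eqref{product}, with $\sigma\in C_b^5$, $b=0$, $u_0=1$ and $v_0=0$. Let $Z\sim N(0,1)$. For all large $R$ such that $V_R>0$,
\begin{equation}\label{clt}
d_{\rm TV}\big(F_R/\sqrt{V_R},Z\big)\le C\,V_R^{-1}\sqrt{R\gamma_R^3}.
\end{equation}
If $V_R\ge cR\gamma_R$ for some $c>0$, the rate is $R^{-1/2}$ when $0<\gamma(\bR)<\infty$, and $R^{-a/2}$ when $\gamma(dx)=|x|^{-a}dx$ with $0<a<1$. In both cases this lower bound on $V_R$ holds if $\gamma_0\ne0$ and $\sigma=\vartheta\sigma_1$, where $\sigma_1(1)\neq0$ and $\vartheta>0$ is small enough.
\end{theorem}

These are the rates found in \cite{BNQZ} for the linear equation.

\medskip
Section \ref{sec2} contains the definitions and the estimates on the noise. Theorems \ref{MR1} and \ref{MR2} are proved in Section \ref{sec3}, Theorem \ref{MR3} in Section \ref{sec4}, and Theorem \ref{MR4} in Section \ref{sec5}.

\section{Preliminary results}\label{sec2}

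Fix $\alpha\in(5/11,1/2)$ and put
\[
\kappa=1-2\alpha,\qquad \zeta=1/11,\qquad \theta=7/11.
\]
We shall use the relations
\begin{equation}\label{exps}
\kappa<\zeta,\qquad \min(\theta+\alpha-1,\,3\alpha-1)>\zeta,\qquad \min(2\zeta+\alpha,\,2\alpha-2\kappa)>\theta.
\end{equation}
Fix also $\lambda\in\{0,\frac12\}$. The value $\lambda=0$ gives left-point sums. The value $\lambda=\frac12$ gives trapezoidal sums and is used only for Theorem \ref{MR2}.

\subsection{Rough sheets and admissible functions}\label{sec21}

For a function $a$ of one variable, let $a(I)$ be its increment over $I$, and let $a_I=(1-\lambda)a(\inf I)+\lambda a(\sup I)$. Halving $I$ changes a Riemann sum by the bracket
\begin{align}
[a,a'](I)&:=a_{I^-}a'(I^-)+a_{I^+}a'(I^+)-a_Ia'(I)\notag\\
&\phantom{:}=(1-\lambda)a(I^-)a'(I^+)-\lambda a(I^+)a'(I^-).\label{bracket}
\end{align}
For $h\le|I|$ put $[a,a']_h(I)=\sum_{K\in\cD_h(I)}[a,a'](K)$.

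For a function $u$ of two variables, write $u^s=u(\cdot,s)$ and $u^J=u^{\sup J}-u^{\inf J}$. Its rectangular increment is $u(I\times J)=u^J(I)$. We also put $u_J(r)=u(r,\cdot)_J$ and $u_{I\times J}=(u_J)_I$.

Up to its endpoints, every interval of length at most one is a disjoint union of dyadic intervals, with at most two of each length. We call this its \emph{binary decomposition}. It turns H\"older bounds on dyadic intervals into H\"older bounds on all intervals.

Let $X$ be a continuous real function on $\bS$, and let $\Gamma$ be a finite, nonnegative, symmetric measure on $\bS\times\bS$. Define
\begin{align*}
E_h^\pm(I;J',J)&=\bigcup_{K\in\cD_h(I)}(K^\mp\times J')\times(K^\pm\times J),\\
\omega_h(I;J',J)&=\Gamma(E_h^+\cup E_h^-),\\
\bA_h(I;J',J)&=[X^{J'},X^J]_h(I)-(1-\lambda)\Gamma(E_h^+)+\lambda\Gamma(E_h^-).
\end{align*}
Both $\omega_h$ and $\bA_h$ are additive in each of their three arguments.

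\begin{definition}{\rm
The pair $(X,\Gamma)$ is \emph{normalized} if $\Gamma(\bS\times B)\le|B|$ for all Borel sets $B$, and if the bounds
\begin{equation}\label{normalized}
|X(I\times J)|\le|I|^\alpha|J|^\alpha,\qquad |\bA_h(I;J',J)|\le h^{3\zeta}|I|^\theta|J'|^\alpha|J|^\alpha
\end{equation}
and their transposes hold for all dyadic $I,J,J'$ and all $h\le|I|$. It has \emph{size $\rho$ at scale $\delta$} if it becomes normalized when lengths are divided by $\delta$, $X$ by $\rho$, and $\Gamma$ by $\rho^2$. It is a \emph{rough sheet} if this holds for some $(\delta,\rho)$.}
\end{definition}

Let $(X,\Gamma)$ be normalized, let $Q=I_*\times J_*$ be a unit cell, and put
\[
e_h(I,J)=h^\zeta|I|^\theta|J|^\alpha+\omega_h(I;\bR,J).
\]
Below, $I\subset I_*$ and $J'\subset J_*$ are dyadic and $h\le|I|$, while $J$ ranges over \emph{all} dyadic intervals of the domain. For a continuous function $a$ on the closure of $I_*$, let $|a|_*$ be the least $A$ such that
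\begin{equation}\label{edge}
|a(I)|\le A|I|^\alpha,\qquad |[a,X^J]_h(I)|\le A\,e_h(I,J).
\end{equation}
For functions of $s$ we use the transposed definition. For a continuous $u:\overline Q\to\bR^n$, let $\sn u$ be the least $A$ such that $|u^s|_*\le A$ for all $s$,
\begin{equation}\label{mixed}
\begin{gathered}
|u(I\times J')|\le A|I|^\alpha|J'|^\alpha,\\
|[u^{J'},X^J]_h(I)|\le A\big(|J'|^\alpha e_h(I,J)+\omega_h(I;J',J)\big),
\end{gathered}
\end{equation}
and the transposes of these three conditions hold. The norm $\|u\|=\sup_Q|u|+\sn u$ is complete, because $\sn\cdot$ is lower semicontinuous under pointwise convergence.

If the sheet has size $\rho$ at scale $\delta$, the seminorms \emph{at $(\delta,\rho)$} on cells of side $\delta$ are defined through the rescaling above. The values of $u$ are not rescaled.

\begin{definition}{\rm
A continuous function on $\bS$, or on a cell $[0,T']^2$, is \emph{admissible} if, for some such $(\delta,\rho)$, its seminorm is finite on every cell of side $\delta$ in its domain.}
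\end{definition}

\subsection{Inequalities}

\begin{lemma}\label{lem:scale}
If $(X,\Gamma)$ has size $\rho$ at scale $\delta$, then it has size $\tau^{10/11}\rho$ at scale $\tau\delta$. Passing from $(\delta,\rho)$ to $(\tau\delta,\tau^a\rho)$, with $a\in\{10/11,1\}$, multiplies $|\cdot|_*$ and $\sn\cdot$ by at most $\tau^{2/11}$.
\end{lemma}

\begin{proof}
The first claim follows from $2\alpha>10/11$ and $3\zeta+\theta+2\alpha>20/11$. In the original variables, the right-hand sides in \eqref{edge} are $A\delta^{-\alpha}|I|^\alpha$ and
\[
A\big(\rho\,\delta^{-\zeta-\theta-\alpha}h^\zeta|I|^\theta|J|^\alpha+\rho^{-1}\omega_h(I;\bR,J)\big).
\]
Each term grows by a factor of at least $\tau^{-2/11}$, since $\zeta+\theta+\alpha>13/11$. The same is true in \eqref{mixed}.
\end{proof}

The next lemma is a discrete form of Young's estimate. In it, $K$ ranges over the dyadic subintervals of $I$ of length at least $h$.

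\begin{lemma}\label{lem:sum}
{\rm(1)} Let $A$ and $\omega\ge0$ be additive, with $|A(K)|\le c|K|^\theta+\omega(K)$. If $|\phi|\le1$ and $|\phi(K)|\le|K|^\alpha$, then
\[
\Big|\sum_{K\in\cD_h(I)}\phi(r_K)A(K)\Big|\lesssim c|I|^\theta+\omega(I).
\]

{\rm(2)} Let $A(r,K)$ be additive in $K$. Suppose that $|A(r,K)|\le c|K|^\alpha$, and that the increment of $A(\cdot,K)$ over any dyadic $K'\subset I$ is at most $c|K'|^\alpha|K|^\alpha$ in absolute value. If $r_K'$ is either endpoint of $K$, then
\[
\Big|\sum_{K\in\cD_h(I)}A(r'_K,K)\Big|\lesssim c\big(|I|^\alpha+|I|h^{-\kappa}\big).
\]
\end{lemma}

\begin{proof}
Successive halving gives
\[
\sum_{K\in\cD_h(I)}A(r_K,K)=A(r_I,I)+\sum_{h<k\le|I|}\ \sum_{K\in\cD_k(I)}\big(A(r_{K^+},K^+)-A(r_K,K^+)\big).
\]
For (1), take $A(r,K)=\phi(r)A(K)$. Level $k$ contributes at most $c|I|k^{\theta+\alpha-1}+k^\alpha\omega(I)$. For (2), level $k$ contributes at most $c|I|k^{-\kappa}$, and changing endpoints costs at most $c|I|h^{-\kappa}$.
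\end{proof}

\begin{lemma}\label{lem:reg}
Let the sheet have size $\rho$ at scale $\delta$. Then $|a|_*\le\delta\,{\rm Lip}(a)$. If $v(z)$ is the integral of $f$ over the rectangle between the lower left corner of a cell $Q$ and $z\in Q$, then $\|v\|\lesssim\delta\|f\|_{L^2(Q)}$. Both bounds hold without the terms $\omega_h$ in \eqref{edge} and \eqref{mixed}.
\end{lemma}

\begin{proof}
By scaling we may take $\delta=\rho=1$. Then $|[a,X^J]_h(I)|\le{\rm Lip}(a)|I|h^\alpha|J|^\alpha$. For any interval $J'$, the Cauchy--Schwarz inequality bounds $\int_{I\times J'}|f|$ by $\|f\|_2|I|^{1/2}|J'|^{1/2}$. Hence
\[
|[v^{J'},X^J]_h(I)|\le\|f\|_2\,h^\alpha|I|^{1/2}|J'|^{1/2}|J|^\alpha.
\]
Finally, $h^\alpha|I|^{1/2}\le h^\zeta|I|^\theta$ for $h\le|I|\le1$.
\end{proof}

\subsection{Gaussian sheets}

Global existence will follow from the next hypothesis, in which $M\ge1$:
\[
{\bf(G)}\qquad\text{$(X,\Gamma)$ has size $\delta\big(M+C_0\sqrt{\log(1/\delta)}\big)$ at every scale $\delta$.}
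\]

\begin{lemma}\label{lem:gauss}
{\rm(1)} Let $X$ be a continuous centered Gaussian sheet with $\bE[X(B)X(B')]=\Gamma(B\times B')$ for rectangles $B,B'$, where $\Gamma(\bS\times B)\le c_\Gamma|B|$. Then {\bf(G)} holds with a deterministic $C_0$ and a random $M$ satisfying $\bP(M>x)\le Ce^{-cx^2}$. The constants depend only on $(\alpha,T,c_\Gamma)$.

{\rm(2)} If $X$ is a fractional Brownian sheet with $\alpha<H\le1/2$, and $\lambda=\frac12$, then $(X,0)$ is almost surely a rough sheet.
\end{lemma}

\begin{proof}
Put $H=1/2$ in case (1). In both cases $\bA_h$ is centered. In (1) this holds by definition. In (2) the covariance is a product, so the two terms in \eqref{bracket} have the same mean. We claim that
\begin{equation}\label{var}
\|X(I\times J)\|_2\le C(|I||J|)^H,\qquad \|\bA_h(I;J',J)\|_2\le Ch^{2H-\frac12}|I|^{\frac12}(|J'||J|)^H.
\end{equation}
In (1), Schur's test shows that the covariance is bounded on $L^2(\bS)$ by $c_\Gamma$. This gives \eqref{var}, because $\bA_h$ is a double Wiener integral whose kernel has squared $L^2$ norm at most $h|I||J'||J|$. In (2), Wick's formula bounds the variance of $\bA_h$ by
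\[
C(|J'||J|)^{2H}h^{4H}\sum_{1\le i,j\le|I|/h}(1+|i-j|)^{4H-4},
\]
and \eqref{var} follows again.

The bounds \eqref{var} are unchanged when lengths are divided by $\delta$, $X$ by $\delta^{2H}$, and $\Gamma$ by $\delta^{4H}$. So is the bound on the marginal of $\Gamma$. After this rescaling, let $\rho_\delta\ge1$ be the least number such that $(X/\rho_\delta,\Gamma/\rho_\delta^2)$ is normalized.

By hypercontractivity and $h\le|I|$, the ratios of the two sides in \eqref{normalized} have $L^p(\Omega)$ norms at most $C\sqrt p\,(|I||J|)^{H-\alpha}$ and $Cp\,(h|J'||J|)^{H-\alpha}$. There are at most $2T/(\delta h)$ dyadic intervals of length at least $h$. Bounding suprema by sums, we obtain $\bE[\rho_\delta^{2p}]\le(Cp)^p\delta^{-3}$ for $p\ge2/(H-\alpha)$. Therefore
\[
\bP(\rho_\delta>x)\le C\delta^{-3}e^{-cx^2}.
\]
This proves (2). For (1), choose $C_0$ with $cC_0^2\ge4$ and sum over $\delta$.
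\end{proof}

Part (1) applies to the sheet in \eqref{sheet}, with $c_\Gamma=\Lambda([-T,T]^2)$. For this sheet, $\Gamma$ always denotes its covariance measure.

\section{Existence and uniqueness: Proof of Theorems \ref{MR1} and \ref{MR2}}\label{sec3}

Until the last paragraph, this section is deterministic. We study \eqref{sheet} for a rough sheet $(X,\Gamma)$ and an $\bR^n$-valued unknown. We assume that $\sigma\in C_b^4(\bR^n;\bR^n)$, that $\varphi,\psi$ are Lipschitz, and that $\bb$ is measurable with
\begin{equation}\label{drift}
|\bb(z,y)|\le\beta(z),\qquad|\bb(z,y)-\bb(z,y')|\le\beta(z)|y-y'|,\qquad\beta\in L^2(\bS).
\end{equation}
In Steps 1--3 the sheet is normalized and $Q$ is a unit cell. Transposed estimates are proved in the same way as the ones displayed.

\subsection{Step 1: Composition}

\begin{lemma}\label{lem:comp}
Let $\sn u\le3$. Suppose that $F$ and its derivatives up to order three are bounded by one on a convex set containing $u(\overline Q)$. Then $\|F(u)\|\lesssim1$. Consequently, if $\sn u,\sn v\le2$, then
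\begin{equation}\label{comp}
\|\sigma(u)\|\le C,\qquad\|\sigma(u)-\sigma(v)\|\le C\|u-v\|,
\end{equation}
where $C$ depends only on $\alpha$, $n$ and $\|\sigma\|_{C^4_b}$.
\end{lemma}

\begin{proof}
Put $g=F(u)$ and $\phi=\nabla F(u)$. The identity
\[
g^s(I)=\int_0^1\nabla F\big(u(r_I,s)+xu^s(I)\big)\,dx\cdot u^s(I)
\]
gives $|g^s(I)|\lesssim|I|^\alpha$ and $|g(I\times J')|\lesssim|I|^\alpha|J'|^\alpha$. The same bounds hold for $\phi$.

For $K\in\cD_h(I)$, Taylor's formula at $u(r_K,s)$ gives
\begin{equation}\label{taylor}
\begin{gathered}
g^s(K^\pm)=\phi(r_K,s)\cdot u^s(K^\pm)+\varrho^\pm_K(s),\\
|\varrho_K^\pm(s)|\lesssim h^{2\alpha},\qquad|\varrho_K^\pm(J')|\lesssim h^{2\alpha}|J'|^\alpha.
\end{gathered}
\end{equation}
The last bound uses the integral form of the remainder, the Lipschitz continuity of $\nabla^2F$, and \eqref{mixed}. The remainders contribute $O(|I|h^{3\alpha-1}|J|^\alpha)$ to $[g^s,X^J]_h(I)$, and $|J'|^\alpha$ times this amount to $[g^{J'},X^J]_h(I)$. Both are acceptable by \eqref{exps}.

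The main term of $[g^s,X^J]_h(I)$ is $\sum_K\phi(r_K,s)\cdot[u^s,X^J](K)$. It is $O(e_h(I,J))$ by Lemma \ref{lem:sum}(1). For $J'=[s,s')$, the main term of $[g^{J'},X^J]_h(I)$ is
\[
\sum_K\phi(r_K,s')\cdot[u^{J'},X^J](K)+\sum_K\phi^{J'}(r_K)\cdot[u^s,X^J](K).
\]
By the same lemma, it is $O(|J'|^\alpha e_h(I,J)+\omega_h(I;J',J))$. Hence $\|g\|\lesssim1$.

It remains to prove the second bound in \eqref{comp} when $0<\e:=\|u-v\|\le1$. Apply the first claim to the pair $(v,(u-v)/\e)$ and to $F(y,y')=(\sigma(y+\e y')-\sigma(y))/\e$ on $\{|y'|\le1\}$.
\end{proof}

\subsection{Step 2: Integration}

For a dyadic rectangle $I\times J\subset Q$, $h\le|I|$ and $k\le|J|$, put
\[
S_{h,k}=\sum_{K\in\cD_h(I)}\sum_{L\in\cD_k(J)}g_{K\times L}\,X(K\times L).
\]

\begin{proposition}\label{prop:int}
Let $\|g\|\le1$. Then $S_{h,k}$ has a limit $\int_{I\times J}g\,dX$ as $h,k\to0$. For every $\ell\le|J|$,
\begin{equation}\label{strip}
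\Big|\int_{I\times J}g\,dX-S_{|I|,\ell}\Big|\lesssim|I|^\theta|J|^\alpha+\ell^\zeta|I|^\alpha|J|^\theta.
\end{equation}
\end{proposition}

\begin{proof}
Define
\begin{gather*}
D_h^1=S_{h/2,|J|}-S_{h,|J|},\qquad D_k^2=S_{|I|,k/2}-S_{|I|,k},\\
D_{h,k}=S_{h/2,k/2}-S_{h,k/2}-S_{h/2,k}+S_{h,k}.
\end{gather*}
If the three series below converge absolutely, then the limit exists and
\begin{equation}\label{series}
\int_{I\times J}g\,dX-S_{|I|,\ell}=\sum_{h\le|I|}D_h^1+\sum_{k\le\ell}D_k^2+\sum_{h\le|I|,\,k\le|J|}D_{h,k}.
\end{equation}
As $K$ ranges over all dyadic intervals, the sets $K^\mp\times K^\pm$ are pairwise disjoint. Since $\Gamma(\bS\times(I\times J))\le|I||J|$, it follows that
\begin{equation}\label{disjoint}
\sum_h\omega_h(I;\bR,J)\le|I||J|,\qquad\sum_{h,k}\sum_{L\in\cD_k(J)}\sum_\pm\omega_h(I;L^\mp,L^\pm)\le|I||J|.
\end{equation}
By \eqref{bracket}, $D_h^1=[g_J,X^J]_h(I)$, so $|D_h^1|\le e_h(I,J)$. This and its transpose give
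\[
\sum_h|D_h^1|\lesssim|I|^\theta|J|^\alpha,\qquad\sum_{k\le\ell}|D_k^2|\lesssim\ell^\zeta|J|^\theta|I|^\alpha+|I||J|.
\]
Applying \eqref{bracket} in both variables, we find
\[
D_{h,k}=\sum_{L\in\cD_k(J)}\Big((1-\lambda)[g^{L^-},X^{L^+}]_h(I)-\lambda[g^{L^+},X^{L^-}]_h(I)\Big).
\]
Hence, by \eqref{mixed},
\[
|D_{h,k}|\lesssim h^\zeta k^{-\kappa}|I|^\theta|J|+k^\alpha\omega_h(I;\bR,J)+\sum_{L\in\cD_k(J)}\sum_\pm\omega_h(I;L^\mp,L^\pm).
\]
By \eqref{disjoint} and $\kappa<\zeta$, the sum over $h\le k$ is $O(|I|^\theta|J|)$. By the transposed estimate, the sum over $h>k$ is $O(|I||J|^\theta)$. Inserting these bounds in \eqref{series} proves \eqref{strip}.
\end{proof}

\subsection{Step 3: The integral is admissible}

The integral is additive over rectangles, and \eqref{strip} with $\ell=|J|$ shows that it is $O(|I|^\alpha|J|^\alpha)$. By binary decomposition, there is a continuous function $v$ on $\overline Q$ that vanishes on the bottom and left edges and satisfies $v(I\times J)=\int_{I\times J}g\,dX$. The next proposition is the key estimate.

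\begin{proposition}\label{prop:close}
If $\|g\|\le1$, then $\|v\|\lesssim1$. If moreover $\lambda=0$, then
\begin{equation}\label{precise}
\Big|[v^{J'},X^J]_h(I)-\int_{E_h^+(I;J',J)}g(z)\,\Gamma(dz,dz')\Big|\lesssim h^\zeta|I|^\theta|J'|^\alpha|J|^\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Only the brackets remain to be estimated. Put $\ell=\min(|J'|,h^2)$, so that
\begin{equation}\label{loss}
|J'|^\alpha+|J'|\ell^{-\kappa}\lesssim h^{-2\kappa}|J'|^\alpha.
\end{equation}
Let $K\in\cD_h(I)$. We claim that
\begin{equation}\label{thin}
v(K^\pm\times J')=\sum_{L\in\cD_\ell(J')}g_L(r_K)\,X(K^\pm\times L)+O(h^\theta|J'|^\alpha).
\end{equation}
With $g_{K^\pm\times L}$ in place of $g_L(r_K)$, this is \eqref{strip}, because $\ell^\zeta h^\alpha\le h^{2\zeta+\alpha}\le h^\theta$. To change the coefficient, let $r$ be an endpoint of $K^\pm$ and apply Lemma \ref{lem:sum}(2) to
\[
A(s,L)=\big(g(r,s)-g(r_K,s)\big)X(K^\pm\times L),\qquad c=h^{2\alpha}.
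\]
By \eqref{loss}, the change costs $O(h^{2\alpha-2\kappa}|J'|^\alpha)$. In view of \eqref{exps}, this proves \eqref{thin}.

Multiply \eqref{thin} by $X(K^\mp\times J)$ and sum over $K$. We obtain
\begin{equation}\label{main}
[v^{J'},X^J]_h(I)=\sum_{K\in\cD_h(I)}\sum_{L\in\cD_\ell(J')}g_L(r_K)\,[X^L,X^J](K)+O\big(|I|h^{\theta+\alpha-1}|J'|^\alpha|J|^\alpha\big).
\end{equation}
The error is bounded by the right-hand side of \eqref{precise}. We split $[X^L,X^J](K)$ into $\bA_h(K;L,J)$ and the terms that involve $\Gamma$.

For the first part, put
\[
A(s,L)=\sum_{K\in\cD_h(I)}g(r_K,s)\,\bA_h(K;L,J).
\]
Apply Lemma \ref{lem:sum}(1) to $g^s$ and to its increments in $s$, using \eqref{normalized}. This shows that $A$ satisfies the assumptions of Lemma \ref{lem:sum}(2) with $c\lesssim h^{3\zeta}|I|^\theta|J|^\alpha$. By \eqref{loss}, the first part is $O(h^{3\zeta-2\kappa}|I|^\theta|J'|^\alpha|J|^\alpha)$, and $3\zeta-2\kappa>\zeta$.

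The second part is at most $\omega_h(I;J',J)$, since $|g|\le1$. Thus
\[
|[v^{J'},X^J]_h(I)|\lesssim h^\zeta|I|^\theta|J'|^\alpha|J|^\alpha+\omega_h(I;J',J).
\]
Summing over the binary decomposition of $[\inf J_*,s)$ gives $|v^s|_*\lesssim1$. Hence $\|v\|\lesssim1$.

If $\lambda=0$, the second part differs from the integral in \eqref{precise} by $O(h^\alpha\omega_h(I;J',J))$, because $g$ is H\"older continuous. Both marginals of $\Gamma$ have density at most one, so $\omega_h(I;J',J)\le|I|\min(|J'|,|J|)$. This proves \eqref{precise}.
\end{proof}

\subsection{Step 4: Local existence and uniqueness}\label{sec34}

Let the sheet have size $\rho$ at scale $\delta$, and let $Q$ be a cell of side $\delta$ with lower left corner $z_0=(r_0,s_0)$. On $Q$, equation \eqref{sheet} reads $u=w+\mathcal T(u)$, where
\[
w(r,s)=u(r,s_0)+u(r_0,s)-u(z_0),\qquad\mathcal T(u)(z)=\int_{[z_0,z]}\big(\sigma(u)\,dX+\bb(z',u(z'))\,dz'\big).
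\]
By Lemmas \ref{lem:reg} and \ref{lem:comp} and Proposition \ref{prop:close}, there is $C_\sigma\ge1$ such that, whenever $\sn u,\sn v\le2$,
\begin{equation}\label{contraction}
\|\mathcal T(u)\|\le q_Q,\quad\|\mathcal T(u)-\mathcal T(v)\|\le q_Q\|u-v\|,\quad q_Q:=C_\sigma\big(\rho+\delta\|\beta\|_{L^2(Q)}\big).
\end{equation}
The constant $C_\sigma$ depends only on $\alpha$, $n$ and $\|\sigma\|_{C_b^4}$.

\begin{lemma}\label{lem:cell}
Suppose that $q_Q\le\frac12$ and that the data on the bottom and left edges of $Q$ have seminorm $|\cdot|_*\le1$. Then the equation on $Q$ has exactly one solution with $\sn u\le2$, and it is the limit of the Picard iterates started at $w$. The seminorm of $u$ on the top edge exceeds that on the bottom edge by at most $q_Q$. The same holds for the right and left edges.
\end{lemma}

\begin{proof}
The rectangular increments of $w$ vanish, so $\sn w\le1$. By \eqref{contraction}, the map $u\mapsto w+\mathcal T(u)$ is a contraction of the complete set $\{\sn u\le2\}$. The restrictions of $w$ to opposite edges differ by a constant, which gives the last claim.
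\end{proof}

By Lemmas \ref{lem:scale} and \ref{lem:reg}, these assumptions hold on the cell $[0,\delta)^2$ if $\delta$ is small. Hence every rough sheet admits a local solution.

Conversely, let $u$ be an admissible solution. By Lemma \ref{lem:scale}, we have $\sn u\le1$ and $q_Q\le\frac12$ on all cells of every sufficiently small scale. On each such cell, $u$ is the limit of the Picard iterates determined by its values on the bottom and left edges. These iterates are defined by Riemann sums, so they do not depend on $\rho$, $\alpha$ or $T$. By induction over the cells, two admissible solutions coincide. The same argument shows that the solutions of \eqref{wave} obtained for different $T$ or $\alpha$ are consistent.

Together with Lemma \ref{lem:gauss}(2), this proves Theorem \ref{MR2}.

\subsection{Step 5: Global existence}

\begin{proposition}\label{prop:global}
Assume {\bf(G)}, and let $N\ge2+\|\beta\|_2^2+{\rm Lip}(\varphi)+{\rm Lip}(\psi)$. Then \eqref{sheet} has an admissible solution on $\bS$. Moreover, there are numbers $\delta$, $m$ and $\nu$, determined by $(M,N,C_0,C_\sigma,T)$, with
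\begin{equation}\label{scales}
\begin{gathered}
1\le m\le\nu\le C\big(M+\sqrt{\log N}\big),\qquad\delta^{-1}\le CN2^{13\nu},\\
\bar q:=C_\sigma\delta\big(m+\sqrt N\big)\le\tfrac12,
\end{gathered}
\end{equation}
such that the sheet has size $m\delta$ at scale $\delta$, and $\sn u\le1$ at $(\delta,m\delta)$ on every cell. The constant $C$ depends only on $(C_0,C_\sigma,T)$.
\end{proposition}

\begin{proof}
For a power of two $\nu$, let $\delta(0)$ be the largest dyadic scale not exceeding $(16C_\sigma^2N\nu)^{-1}$. Put
\[
\delta(j)=2^{-6j}\delta(0),\qquad\delta=\delta(2\nu),\qquad m=M+C_0\sqrt{\log(1/\delta)}.
\]
Then $m\le C(M+\sqrt{\log N}+\sqrt\nu)$. We may therefore choose $\nu\le C(M+\sqrt{\log N})$ such that $\nu\ge4C_\sigma Tm$. This gives \eqref{scales}. By {\bf(G)}, the sheet has size $m\delta(j)$ at scale $\delta(j)$ for every $j\le2\nu$.

Divide $\bS$ into square blocks of side $T/\nu\le1$, indexed by $0\le i,j<\nu$. On the block $(i,j)$ we work at $(\delta',m\delta')$, where $\delta'=\delta(i+j)$. A row or a column of this block contains $T/(\nu\delta')$ cells. By the Cauchy--Schwarz inequality, the sum over these cells satisfies
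\begin{equation}\label{rowsum}
\sum_Qq_Q\le C_\sigma\frac{Tm}{\nu}+C_\sigma\sqrt{\delta'}\,\|\beta\|_2\le\frac12.
\end{equation}

Suppose that the data have seminorm at most $\frac12$ on every cell edge in the bottom and left sides of the block. By \eqref{rowsum}, Lemma \ref{lem:cell} applies successively to all cells of the block, and all edge seminorms stay below one. The blocks above and to the right use the scale $2^{-6}\delta'$. By Lemma \ref{lem:scale}, the data they receive have seminorm at most $2^{-12/11}<\frac12$. On the axes, the seminorms are at most $N\delta(0)\le\frac12$ by Lemma \ref{lem:reg}.

Induction on $i+j$ now produces a solution on $\bS$ with $\sn u\le2$ on each cell of each block. Since $i+j<2\nu$, Lemma \ref{lem:scale} gives $\sn u\le1$ at the scale $\delta$.
\end{proof}

\subsection{Dependence on the data and on the noise}

We first prove a Lipschitz estimate. It matters in Section \ref{sec5} that the exponent $7/8$ is less than one.

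\begin{proposition}\label{prop:lip}
In the setting of Proposition \ref{prop:global}, let $\tilde u$ solve \eqref{sheet} with $\varphi$ replaced by $\varphi+y_0$, where $y_0\in\bR^n$, and $\bb$ replaced by $\tilde\bb$. Suppose that $\tilde\bb$ satisfies \eqref{drift} and that $|\bb-\tilde\bb|(z,y)\le f(z)$. Then
\[
\sup_\bS|u-\tilde u|\le\exp(CN^{7/8})\big(|y_0|+\|f\|_2\big),
\]
where $C$ depends only on $(\alpha,n,M,C_0,C_\sigma,T)$.
\end{proposition}

\begin{proof}
Put $B=|y_0|+\|f\|_2$. We work on the uniform grid of mesh $\delta$ given by \eqref{scales}, which serves both solutions. For the cell $(i,j)$, let $c_{ij}$ be the value of $|u-\tilde u|$ at its lower left corner. Let $a_{ij}$ and $a'_{ij}$ be the seminorms of $u-\tilde u$ on its bottom and left edges. Since $q_Q\le\bar q\le\frac12$ and $\delta\le\bar q$, \eqref{contraction} and Lemma \ref{lem:reg} give
\[
d_{ij}:=\|(u-w)-(\tilde u-\tilde w)\|\le C\bar q\,(c_{ij}+a_{ij}+a'_{ij}+B).
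\]
Moreover,
\[
a_{i,j+1}\le a_{ij}+d_{ij},\qquad a'_{i+1,j}\le a'_{ij}+d_{ij},\qquad c_{i+1,j}\le c_{ij}+a_{ij},
\]
with $a_{i0}=a'_{0j}=0$ and $c_{0j}\le B$. Take $\mu=C'\sqrt{\bar q}$, with $C'$ so large that $2C\bar q(1+\mu)\le\mu^2$. Induction on $i+j$ gives
\[
c_{ij}\le B(1+\mu)^{i+j},\qquad\max(a_{ij},a'_{ij})\le\mu B(1+\mu)^{i+j}.
\]
Hence $\sup|u-\tilde u|\le CB\exp(2T\mu/\delta)$. Finally, \eqref{scales} yields
\[
(\mu/\delta)^2\le C(m+\sqrt N)/\delta\le CN^{3/2}2^{C\sqrt{\log N}}\le CN^{7/4}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:stab}
Let $\lambda=0$ and $n=1$. Let $(X_j,\Gamma_j)$ satisfy {\bf(G)} with common constants, and suppose that $X_j$ converges at all dyadic points to a continuous function $X$. Suppose that $\Gamma_j\to\Gamma$ weakly and that, for some bounded function $c$ and all continuous $F$,
\begin{equation}\label{trace}
\int_{\{z<z'\}}F\,d\Gamma_j\longrightarrow\int_{\{z<z'\}}F\,d\Gamma+\int_\bS F(z,z)c(z)\,dz.
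\end{equation}
Let $(\varphi_j,\psi_j)\to(\varphi,\psi)$ uniformly, with bounded Lipschitz constants. Then the corresponding solutions $u_j$ converge uniformly to the solution driven by $(X,\Gamma)$ with drift $\bb+c\,\sigma\sigma'$.
\end{proposition}

\begin{proof}
Proposition \ref{prop:global} provides a common grid. Constants in this proof may depend on that grid, but not on $j$.

\emph{An expansion of the integral.} We drop the index $j$ for the moment. Let $I\times J$ be a dyadic rectangle inside a cell, and let $S_{h,k}$ be the Riemann sums of $g=\sigma(u)$. Write $\lfloor r\rfloor_h=h\lfloor r/h\rfloor$, and put
\begin{align*}
P_{h,k}&=\{(z,z'):z'\in I\times J,\ r<\lfloor r'\rfloor_h,\ s<\lfloor s'\rfloor_k\},\\
\mathcal N_h&=\{(z,z'):z'\in I\times J,\ z<z'\}\setminus P_{h,h}.
\end{align*}
Then $\mathcal N_h\downarrow\emptyset$ as $h\to0$. We claim that
\begin{equation}\label{expansion}
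\int_{I\times J}\sigma(u)\,dX=S_{h,h}+\int_{\mathcal N_h}\sigma(u(z))\sigma'(u(z'))\,\Gamma(dz,dz')+O(h^{\zeta-\kappa}).
\end{equation}

For $K\in\cD_h(I)$, $s\in\overline J$ and dyadic $L\subset J$, define
\[
B(K;s,L)=[u^s,X^L](K)-\int_{(K^-\times[0,s))\times(K^+\times L)}\sigma(u(z))\,\Gamma(dz,dz').
\]
Decompose $[0,s)$ into sides of cells and a binary decomposition of the rest. Using the equation, \eqref{precise} and Lemma \ref{lem:reg}, we get for dyadic $I'\subset I$
\[
\Big|\sum_{K\in\cD_h(I')}B(K;s,L)\Big|\le Ch^\zeta|I'|^\theta|L|^\alpha.
\]
The increment in $s$ over a dyadic $J'$ satisfies the same bound with an extra factor $|J'|^\alpha$. By Lemma \ref{lem:sum}(1) and \eqref{taylor}, the function
\[
A(s,L)=\sum_{K\in\cD_h(I)}\Big(\sigma'(u(r_K,s))B(K;s,L)+\varrho_K^-(s)X(K^+\times L)\Big)
\]
satisfies the assumptions of Lemma \ref{lem:sum}(2) with constant $Ch^\zeta$.

Now $S_{h/2,k}-S_{h,k}=\sum_{L\in\cD_k(J)}[g^{s_L},X^L]_h(I)$, and the sets $(K^-\times[0,s_L))\times(K^+\times L)$ form a partition of $P_{h/2,k}\setminus P_{h,k}$. Using also the H\"older continuity of $u$, we obtain
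\[
S_{h/2,k}-S_{h,k}=\int_{P_{h/2,k}\setminus P_{h,k}}\sigma(u(z))\sigma'(u(z'))\,d\Gamma+O(h^\zeta k^{-\kappa}+h^\alpha+k^\alpha).
\]
Apply this and its transpose along the sequence $(h,h),(h/2,h),(h/2,h/2),\dots$ and sum. This proves \eqref{expansion}.

\emph{Passage to the limit.} The $u_j$ are bounded in a H\"older space. Let $u$ be the uniform limit of a subsequence. The marginals of $\Gamma$ have bounded densities, so $\Gamma$ does not charge the boundary of any product of intervals. Hence the quantities $\omega_h$ and $\bA_h$ converge. It follows that $(X,\Gamma)$ satisfies {\bf(G)} and that $u$ is admissible for it.

Let $j\to\infty$ in \eqref{expansion}, with $h$ fixed. Since $P_{h,h}$ is a finite union of products of intervals, \eqref{trace} gives
\[
u(I\times J)=S_{h,h}+\int_{\mathcal N_h}\sigma(u(z))\sigma'(u(z'))\,d\Gamma+\int_{I\times J}\big(\bb(z,u)+c\,\sigma\sigma'(u)\big)dz+O(h^{\zeta-\kappa}).
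\]
Letting $h\to0$ shows that $u$ solves the limiting equation. By uniqueness, the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MR1}]
By Lemma \ref{lem:gauss}(1), almost surely {\bf(G)} holds for every $T$ and every rational $\alpha\in(5/11,1/2)$. This event involves only the noise. On it, existence follows from Proposition \ref{prop:global}, and uniqueness and consistency follow from Section \ref{sec34}.

Proposition \ref{prop:stab} with $\Gamma_j=\Gamma$ and $c=0$ gives the continuity in the initial data. It also shows that $X\mapsto u$ is continuous on the closed set of sheets satisfying {\bf(G)} with a given $M$. Hence $u$ is measurable. By \eqref{scales}, the $\alpha$-H\"older norm of $u$ on $\bS$ is at most $C/\delta\le Ce^{CM}$. It has all moments, because $M$ has a Gaussian tail.
\end{proof}

\section{Smooth approximations: Proof of Theorem \ref{MR3}}\label{sec4}

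(1) Fix $T$, and let $(X_\e,\Gamma_\e)$ be the sheet and the covariance associated with $\dot W_\e$. This noise satisfies (i) with $\Lambda_\e=\Lambda*\eta_\e*\check\eta_\e$, and these measures are locally bounded uniformly in $\e\le1$. By Lemma \ref{lem:gauss}, {\bf(G)} holds with a common $C_0$ and a tight family $(M_\e)$. The covariance of $W$ is bounded on $L^2$ of each compact set, so $X_\e(z)\to X(z)$ in $L^2(\Omega)$ for every $z$.

The classical solution $u_\e$ is admissible by Lemma \ref{lem:reg}, and its Riemann sums converge to Lebesgue integrals. It is therefore the solution driven by $(X_\e,\Gamma_\e)$.

To verify \eqref{trace}, we return to the coordinates $(t,x)$. Let $\mathcal C=\{|x|<t\}$ and, for continuous $F$, put
\[
\Phi(q)=\frac14\int F(p,p+q)\one_\Delta(p)\one_\Delta(p+q)\,dp.
\]
This function is continuous with compact support. Thus $\int F\,d\Gamma_\e=\int\Phi\,d\Lambda_\e$ converges to $\int F\,d\Gamma$. Since $\Lambda(\partial\mathcal C\setminus\{0\})=0$, dominated convergence gives
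\[
\int_{\{z<z'\}}F\,d\Gamma_\e=\int\Lambda(dq)\int(\Phi\one_{\mathcal C})(q+\e y)\,(\eta*\check\eta)(y)\,dy\longrightarrow\int_{\mathcal C}\Phi\,d\Lambda+2c_\eta\Phi(0).
\]
As $dz=2\,dp$, this is \eqref{trace} with $c=\frac14c_\eta\one_\Delta$.

From any sequence $\e\to0$, extract a subsequence along which $X_\e\to X$ almost surely at all dyadic points. Let $\bar u$ be the pathwise solution with drift $b+c_\eta\sigma\sigma'$. For each fixed $M_0$, Proposition \ref{prop:stab} gives
\[
\one_{\{M_\e\le M_0\}}\sup_\bS|u_\e-\bar u|\longrightarrow0\quad\text{almost surely}
\]
along this subsequence. The tightness of $(M_\e)$ now proves (1).

\medskip
(2) Apply (1) with $b$ replaced by $b-c_\eta\sigma\sigma'$. Then $u(t,x)$ is a limit of random variables that depend only on the noise before time $t+C\e$. Hence $u$ is adapted to the usual augmentation of the filtration of $W$.

The lower left corner $z_Q$ of a cell $Q$ is its earliest point in time. The step functions $\sum_Q\sigma(u(z_Q))\one_Q$ are therefore predictable, and they converge boundedly to $\sigma(u)$. It follows that the Riemann sums converge in $L^2(\Omega)$ to the Walsh--Dalang integral. Thus $u$ satisfies the mild equation in that sense at dyadic points, and by continuity at all points. The solution of that equation is unique \cite{Dalang,Walsh}.\qed

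\section{Gaussian fluctuation: Proof of Theorem \ref{MR4}}\label{sec5}

Write $\sigma=\vartheta\sigma_1$ with $\vartheta\in[0,1]$, and let $\Delta_x$ be the past light cone of $(t,x)$ in $\bR_+\times\bR$. For a continuous function $\xi$, let $\Psi_x(\xi)$ be the value at $(t,x)$ of the classical solution $u$ with $\dot W$ replaced by $\xi$.

By the standard theory of Volterra equations, $\Psi_x$ is of class $C^2$ on $C(\Delta_x)$, with derivatives bounded by $Ce^{C\|\xi\|_\infty}$. Hence $u_\e(t,x)=\Psi_x(\dot W_\e)$ belongs to $\mathbb D^{2,4}$. Moreover, $\Psi_x'(\xi)f=\vartheta\,y(t,x)$, where $y$ has zero initial data and solves
\begin{equation}\label{linearized}
(\partial_t^2-\partial_x^2)y=\vartheta\sigma_1'(u)\,y\,\xi+\sigma_1(u)f.
\end{equation}

\subsection{Moment estimates for the derivatives}

\begin{lemma}\label{lem:der}
There are random variables $\Theta_{x,\e}$, with all moments bounded uniformly in $x$, $\e\le1$ and $\vartheta$, such that at $\xi=\dot W_\e$
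\begin{gather*}
|\Psi_x'f|\le\Theta_{x,\e}\|f\|_2,\qquad|\Psi_x''(f,f')|\le\Theta_{x,\e}\|f\|_2\|f'\|_2,\\
\Big|\Psi_x'f-\frac{\vartheta\sigma_1(1)}2\int_{\Delta_x}f\Big|\le\vartheta^2\,\Theta_{x,\e}\|f\|_2.
\end{gather*}
Here $\|\cdot\|_2$ is the norm of $L^2(\Delta_x)$.
\end{lemma}

\begin{proof}
By stationarity we may take $x=0$. Choose $T\ge2t$. For $\xi\in C(\Delta)$, let $X_\xi$ be the associated sheet. Let $\mathcal G$ be the closed set of $\xi$ such that $(X_\xi,\Gamma_\e)$ satisfies {\bf(G)} with $M=M_0$. By Lemma \ref{lem:gauss}, we can fix $M_0$ so that $\bP(\dot W_\e\in\mathcal G)\ge\frac12$ for all $\e\le1$.

The covariance of $\dot W_\e$ is bounded on $L^2(\Delta)$ uniformly in $\e$. The unit ball of its Cameron--Martin space therefore lies in a fixed ball of $L^2(\Delta)$. Borell's inequality \cite{Borell} states that enlarging a set of Gaussian measure at least $\frac12$ by $a$ times this unit ball gives a set of measure at least $1-e^{-a^2/2}$. Thus, for $a\ge1$, with at least this probability,
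\[
\dot W_\e=\xi_0+g,\qquad\xi_0\in\mathcal G,\qquad\|g\|_2\le Ca.
\]

On this event, we regard $(X_{\xi_0},\Gamma_\e)$ as the driving sheet. We place in the drift both $g$ and any perturbation of it of $L^2$ norm at most one. Proposition \ref{prop:lip} then applies with $N\le Ca^2$. Put $\Theta=\exp(Ca^{7/4})$ and let $\|f\|_2\le1$. Taking difference quotients, we get $|y|\le\Theta$ on $\Delta$ whenever $\|\xi-\dot W_\e\|_2<1$.

Let $\chi\in C_b^\infty(\bR)$ equal the identity on $[-1,1]$. The triple $(u,y/\Theta,\vartheta)$ solves a system of wave equations with diffusion coefficient
\[
\Sigma(y_1,y_2,y_3)=\big(\chi(y_3)\sigma_1(y_1),\ \chi(y_3)\sigma_1'(y_1)\chi(y_2),\ 0\big)\in C_b^4
\]
and drift $(\xi-\xi_0)\Sigma+(0,f\sigma_1(y_1)/\Theta,0)$. Apply Proposition \ref{prop:lip} to this system. It shows that $y$ is Lipschitz in $\xi\in L^2$ near $\dot W_\e$, and in $\vartheta\in[0,1]$, with constant $\exp(C'a^{7/4})$. At $\vartheta=0$, \eqref{linearized} gives $y(t,0)=\frac12\sigma_1(1)\int_{\Delta_0}f$.

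The three bounds thus hold with constant $\exp(C'a^{7/4})$ outside an event of probability $e^{-a^2/2}$. Since $7/4<2$, all moments are bounded.
\end{proof}

\subsection{Quantitative central limit theorem}

Let $\cH$ be the Hilbert space of $W$, and let $F\in\mathbb D^{2,4}$ be centered with variance $V>0$. We use the second-order Poincar\'e inequality in the form
\begin{equation}\label{poincare}
d_{\rm TV}\big(F/\sqrt V,Z\big)\le\frac3V\sup_{a\ge0}\Big(\bE\big\|D^2F(W)\otimes_1DF(W^a)\big\|_\cH^2\Big)^{1/2}.
\end{equation}
Here $W^a=e^{-a}W+\sqrt{1-e^{-2a}}\,W'$, with $W'$ an independent copy of $W$.

The derivation is that of \cite{NPR,Vidotto} and \cite[Appendix A.2]{BNQZ}. By \cite[Chapter 5]{NP}, the left-hand side is at most $2/V$ times the standard deviation of $\langle DF,-DL^{-1}F\rangle_\cH$. Apply the Poincar\'e inequality to this variable, and use
\[
-DL^{-1}F=\int_0^\infty e^{-a}P_aDF\,da,\qquad-D^2L^{-1}F=\int_0^\infty e^{-2a}P_aD^2F\,da.
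\]
Mehler's formula, Jensen's inequality and the exchangeability of $(W,W^a)$ then give \eqref{poincare}.

Let $F_{R,\e}$ be the centered spatial integral of $u_\e$, and let $\mathcal K$ denote convolution with $\Lambda_\e$. By Lemma \ref{lem:der}, we may view $\Psi_x'$ as an element of $L^2(\Delta_x)$ and $\Psi_x''$ as a bounded operator on that space. For $F=F_{R,\e}$, the squared norm in \eqref{poincare} equals
\[
\int_{[-R,R]^4}\big\langle\Psi_{x_1}''\mathcal K\Psi_{x_3}',\ \mathcal K\Psi_{x_2}''\mathcal K\Psi_{x_4}'\big\rangle_{L^2}\,dx_1\cdots dx_4,
\]
where the first derivatives are evaluated at the mollification of $W^a$. By Young's inequality, for a constant $c_1$ independent of $\e\le1$,
\[
\|\one_{\Delta_x}\mathcal K\one_{\Delta_{x'}}\|_{L^2\to L^2}\le C\bar\gamma(x-x'),\qquad\bar\gamma(x):=\gamma([x-c_1,x+c_1]).
\]
By Lemma \ref{lem:der} and H\"older's inequality, the expectation in \eqref{poincare} is at most
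\[
C\int_{[-R,R]^4}\bar\gamma(x_1-x_3)\bar\gamma(x_1-x_2)\bar\gamma(x_2-x_4)\,dx_1\cdots dx_4\le CR\gamma_R^3\qquad\text{for }R\ge c_1.
\]
This proves \eqref{clt} for $F_{R,\e}$, uniformly in $\e$. The moment bounds of Theorem \ref{MR1} are uniform in $\e$, so Theorem \ref{MR3} gives $F_{R,\e}\to F_R$ in $L^2(\Omega)$. The total variation distance is lower semicontinuous under convergence in law, and \eqref{clt} follows.

\subsection{Lower bound for the variance}

Let $\gamma$ be finite and nonzero, or a Riesz kernel. Put $\phi=\one_{[-1,t+1]\times[-2R,2R]}$, so that ${\rm Var}(W(\phi))\le CR\gamma_R$. Since $\gamma_0$ is nonnegative definite and nonzero, it has positive mass in every neighborhood of the origin. Hence, for large $R$ and small $\e$, the function $f=\eta_\e*\Lambda*\phi$ satisfies $c\gamma_R\le f\le C\gamma_R$ on $\Delta_x$ for all $|x|\le R$.

Gaussian integration by parts and the last bound of Lemma \ref{lem:der} give
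\[
\big|\bE[F_{R,\e}W(\phi)]\big|=\Big|\int_{-R}^R\bE[\Psi_x'f]\,dx\Big|\ge\big(c\vartheta|\sigma_1(1)|-C\vartheta^2\big)R\gamma_R.
\]
The bracket is positive for small $\vartheta>0$. Letting $\e\to0$ and applying the Cauchy--Schwarz inequality, we obtain $V_R\ge c'R\gamma_R$. This completes the proof of Theorem \ref{MR4}.\qed

\end{document}
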